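# Failure of the weak type (1,1) inequality for the parabola, for rough kernels, and for lacunary spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer three classical endpoint questions in the negative.

1. The maximal function and the Hilbert transform along the parabola are not of weak type (1,1), and the $L\log\log L$ theorem of Seeger, Tao and Wright is sharp.
2. In every dimension $d\ge2$ there is an odd $\Omega\in L^1(S^{d-1})$ whose rough maximal operator and rough singular integral are not of weak type (1,1). For $d\geq 3$ one can take $\Omega\in H^1(S^{d-1})$.
3. The lacunary spherical maximal operator is not of weak type (1,1) in any dimension $d\ge 2$.

In each case the associated differentiation theorem fails in $L^1$.

## 1. Introduction

For an operator with a smooth Calderón–Zygmund kernel, the $L^p$ theory determines the endpoint. Boundedness on $L^2$ implies weak type (1,1), and Olsen and Villarroya [OV] proved that compactness on $L^p$ is equivalent to compactness from $L^1$ to $L^{1,\infty}$. It is a long-standing problem whether the endpoint survives without smoothness. We show that it fails in all three classical test cases.

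### 1.1. Curves and surfaces

The operators
$$\mathcal M_{\rm par}f(x)=\sup_{r>0}\frac1r\int_{-r}^r|f(x_1-t,x_2-t^2)|\,dt,\qquad H_{\rm par}f(x)={\rm p.v.}\!\int f(x_1-t,x_2-t^2)\frac{dt}t$$
are bounded on $L^p(\mathbb R^2)$ for $1<p<\infty$; see Stein and Wainger [SW]. Whether they are of weak type (1,1) has been open since that theory was developed. After work of Christ and Stein [CS] and Christ [Ch], the best known estimate is due to Seeger, Tao and Wright [STW]. For both operators,
$$|\{|Tf|>\lambda\}|\le C\int\frac{|f|}\lambda\log\log\Big(e^2+\frac{|f|}\lambda\Big).\tag{1}$$

We prove the matching lower bound for every submanifold that has finite order of contact with its tangent plane. Let $1\le m<d$ and $\gamma(u)=(u,\psi(u))$, where $\psi:\mathbb R^m\to\mathbb R^{d-m}$ is smooth, $\psi(0)=0$ and $D\psi(0)=0$. Let $k\not\equiv0$ be continuous on $\mathbb R^m\setminus\{0\}$, homogeneous of degree $-m$, and of mean zero on the unit sphere. Fix $r_0>0$ and put
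$$\mathcal M_\gamma f(x)=\sup_{r<r_0}r^{-m}\!\int_{|t|<r}|f(x-\gamma(t))|\,dt,\qquad T_\gamma f(x)={\rm p.v.}\!\int_{|t|<r_0}f(x-\gamma(t))k(t)\,dt.$$

**Theorem A.** *Suppose that the Taylor series of $\psi$ at $0$ is not zero. There is $c>0$ such that, for every sufficiently small $\lambda>0$, there is a bounded set $E$ of positive measure with*
$$\big|\{\mathcal M_\gamma 1_E>\lambda\}\cap\{|T_\gamma1_E|>\lambda\}\big|\ge c\,\frac{|E|}\lambda\log\log\frac1\lambda .$$
*The same holds for $\mathcal M_{\rm par}$ and $H_{\rm par}$. Thus (1) is sharp, even for indicator functions.*

### 1.2. Rough kernels

For $\Omega\in L^1(S^{d-1})$, extended to be homogeneous of degree zero, let
$$\mathcal M_\Omega f(x)=\sup_{r>0}r^{-d}\!\int_{|y|<r}|\Omega(y)f(x-y)|\,dy,\qquad T_\Omega f(x)={\rm p.v.}\!\int\frac{\Omega(y)}{|y|^d}f(x-y)\,dy.$$
By the method of rotations [CZ], $\mathcal M_\Omega$ is bounded on $L^p$ for $1<p<\infty$, and so is $T_\Omega$ when $\Omega$ is odd.

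Weak type (1,1) is known for $\Omega\in L\log L$. This is due to Christ and Rubio de Francia [CR] for $\mathcal M_\Omega$, and to Seeger [Se] for $T_\Omega$ with $\Omega$ of mean zero, following [Ch, CR, Ho]. Chen and Ji [CJ] recently enlarged the class for $\mathcal M_\Omega$. Stein [St2] asked whether $\Omega\in L^1$ suffices for $\mathcal M_\Omega$. For this question and the corresponding ones for $T_\Omega$, see also [GS].

**Theorem B.** *For every $d\ge2$ there is an odd $\Omega\in L^1(S^{d-1})$ such that neither $\mathcal M_\Omega$ nor $T_\Omega$ is of weak type (1,1). If $d\ge3$, then $\Omega$ can be taken in the Hardy space $H^1(S^{d-1})$.*

### 1.3. Lacunary spheres

Let
$$\mathcal M_{\rm lac}f(x)=\sup_{j\in\mathbb Z}\int_{S^{d-1}}|f(x-2^j\omega)|\,d\sigma(\omega).$$
This operator is bounded on $L^p$ for $p>1$ (C. P. Calderón [Ca], Coifman and Weiss). It maps $H^1$ to $L^{1,\infty}$ [Ch] and satisfies (1) [STW]. Cladek and Krause [CK] improved the last result to $L\log\log\log L\,(\log\log\log\log L)^{1+\varepsilon}$. Failure of weak type (1,1) was recently shown for specially constructed measures in place of $\sigma$ [W1, W2]. The case of the sphere remained open.

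**Theorem C.** *For every $d\ge2$, the operator $\mathcal M_{\rm lac}$ is not of weak type (1,1).*

### 1.4. Consequences

**Corollary D.** *Let $A_r$ be the averages defining one of the maximal operators in Theorems A, B, C, with $r\in2^{\mathbb Z}$ in the last case. There is $0\le f\in L^1(\mathbb R^d)$ with $\limsup_{r\to0}A_rf=\infty$ almost everywhere.*

*In the case of Theorem A one can also arrange $\int\Phi(f)<\infty$, for any given continuous increasing $\Phi$ with $\Phi(0)=0$ and $\liminf_{t\to\infty}\Phi(t)/(t\log\log t)=0$.*

Together with (1), this shows that $L\log\log L$ is exactly the largest local Orlicz class in which differentiation along the parabola holds. The theorem of [OV] also fails for rough kernels.

**Corollary E.** *Let $\Omega$ be the kernel constructed for Theorem B, and let $\chi$ be the indicator of the unit ball. There is a bounded function $a$, with $a(r)\to0$ as $r\to0$, such that the operator with kernel $\chi(x)\chi(y)a(|x-y|)\Omega(x-y)|x-y|^{-d}$ is compact on $L^p$ for all $1<p<\infty$ but is not bounded from $L^1$ to $L^{1,\infty}$.*

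Theorems B and C are qualitative: we do not identify the optimal Orlicz classes. We also leave open the case $\Omega\in H^1(S^1)$.

### 1.5. Method

Section 2 constructs Kakeya sets whose multiplicity varies along the tubes in a prescribed way. The construction is a randomized version of the Perron tree used by Keich [Ke], estimated by Córdoba's $L^2$ method [Co]. The resulting logarithm was suggested by the Bateman–Volberg lower bound for Favard length [BV]. This gives Theorem A. A lower bound of the same order for the bilinear Hilbert transform appears in [BH].

Theorems B and C need a second idea. We first build a large level set using only a small fraction of the pairs (point, direction). We then modify the example at a much finer scale. The used pairs do not notice the modification, while the unused pairs produce a new level set at much larger radii. Iterating exhausts the pairs.

The only non-elementary input to Theorems A–C is the following result, needed for Theorem C when $d\geq3$.

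**Falconer's theorem** ([Fa]; see also [CCHK]). *There is a Lebesgue null set $Z\subset\mathbb R^m$ such that every $x\in\mathbb R^m$ lies on a hyperplane contained in $Z\cup\{x\}$.*

For $m=1$ a hyperplane is a point, and $Z=\emptyset$ works.

We also use the following consequence of Cauchy–Schwarz. If $F\ge0$, $\int F=\mu>0$ and $|\{F>0\}|\le V$, then
$$|\{F>\mu/(2V)\}|\ge \mu^2/(4\|F\|_2^2).\tag{2}$$

## 2. A random Perron tree

Fix an integer $b\ge2$ and $\delta>0$. Let $I_1,I_2,\dots$ be adjacent closed intervals, ordered from left to right, with lengths $\Delta_1\ge\Delta_2\ge\dots>0$. Choose $t_j\in I_j$ independently and uniformly. For $v=\sum_jd_jb^{-j}\in[0,1)$, with digits $d_j\in\{0,\dots,b-1\}$, put
$$\zeta(v)=\sum_jd_jb^{-j}t_j,\qquad X_s(v)=\zeta(v)-sv=\sum_jd_jb^{-j}(t_j-s),$$
$$\rho_s(h)=\frac1{2\delta}\big|\{v:|X_s(v)-h|\le\delta\}\big|.$$
Each $\rho_s$ is a probability density on $\mathbb R$. For $t\in I_i$ and $l>i$ we have $|t_l-t|\le(l-i+1)\Delta_i$. Hence
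$$\sum_{l>i}(b-1)b^{-l}|t_l-t|\le3b^{-i}\Delta_i\qquad(t\in I_i).\tag{3}$$

**Lemma 1.** *Fix $s\in\mathbb R$. Put $a_i={\rm dist}(s,I_i)$, $D_i=\Delta_i+b^i\delta$, and*
$$e_i=\min\big(b/D_i,\ 1/a_i,\ D_i/a_i^2\big).$$

*(a) $\mathbb E\|\rho_s\|_2^2\le C\sum_ie_i$, with $C$ absolute.*

*(b) Let $a,A>0$. The sum of $e_i$ over the indices with $a_i\ge\max(a,\Delta_i/A)$ is at most $C_A/a$, where $C_A$ depends only on $A$.*

*Proof.* (a) We have
$$\|\rho_s\|_2^2\le(2\delta)^{-1}\big|\{(v,v'):|X_s(v)-X_s(v')|\le2\delta\}\big|.$$
Suppose that the digits of $v$ and $v'$ first differ in place $i$, and put $w_i=b^{-i}D_i$. The difference $X_s(v)-X_s(v')$ is an affine function of $t_i$ with slope at least $b^{-i}$ in modulus. So it lies in $[-2\delta,2\delta]$ with probability at most
$$\min(1,4\delta b^i/\Delta_i)\le8\delta/w_i.$$
By (3), it also lies within $3b^{-i}\Delta_i$ of $(v-v')(t_i-s)$. So the probability is zero unless $|v-v'|a_i\le3w_i$.

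The pairs that first differ in place $i$ and satisfy $|v-v'|\le\eta$ have measure at most $\min(b^{1-i},2\eta,b^i\eta^2)$. The last bound holds because a multiple of $b^{-i}$ separates $v$ from $v'$. Taking $\eta=3w_i/a_i$ shows that place $i$ contributes $O(e_i)$.

(b) If $b^i\delta\le\Delta_i$, then $e_i\le2(1+A)^2\int_{I_i}|t-s|^{-2}dt$. These terms sum to $O_A(1/a)$. Otherwise $e_i\le(2/a)\min(b/x_i,1,x_i)$, where $x_i=b^i\delta/a$. The $x_i$ form a geometric progression of ratio $b$, so these terms sum to at most $10/a$. ∎

**Proposition 2.** *Let $\alpha>0$, $\beta=1/(1+\alpha)$ and $n\ge2$. Take $b=2$, $\delta=4^{-n}$ and $I_j=[((j-1)/n)^\beta,(j/n)^\beta]$. There is $c=c(\alpha)>0$ such that*
$$\mathbb E\,\big|\{h:\rho_s(h)>cns^\alpha\}\big|\ge\frac c{ns^\alpha}\qquad(n^{-\beta}\le s\le1).$$

*Proof.* The lengths $\Delta_j$ decrease, and neighbouring lengths are comparable. Choose $2\le J\le n$ with $s\in I_J$. Then $\Delta_J\approx1/(ns^\alpha)$ and $\delta\lesssim2^{-J}\Delta_J$.

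By (3), once $d_1,\dots,d_{J-1}$ are fixed, $X_s(v)$ is confined to an interval of length $O(2^{-J}\Delta_J)$. Thus $|\{\rho_s>0\}|\lesssim\Delta_J$.

If $|i-J|\le1$, then $e_i\lesssim1/\Delta_J$. If $|i-J|\ge2$, then $a_i\gtrsim\max(\Delta_J,\Delta_i)$. Lemma 1 therefore gives $\mathbb E\|\rho_s\|_2^2\lesssim1/\Delta_J$. Now apply (2) and Jensen's inequality. ∎

## 3. Proof of Theorem A

After permuting coordinates, we may assume that $\varphi=\psi_1$ has a nonzero leading Taylor term $P$, homogeneous of degree $l\ge2$, and that $\partial_1P\not\equiv0$. This polynomial is nonzero somewhere on the open set $\{k\ne0\}$.

Changing the signs of $k$ and of the coordinate $x_{m+1}$ if necessary, we find a closed cone $\mathcal C$ with nonempty interior and a small $r_1<r_0/2$ such that
$$k(u)\approx|u|^{-m},\qquad s(u):=\partial_1\varphi(u)\approx|u|^{l-1}\qquad(u\in\mathcal C,\ 0<|u|\le r_1).$$
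We take $r_1\le 1$ so small that $|\psi|\le 1$ and $|s|\le1$ for $|u|\le2r_1$.

Apply Proposition 2 with $\alpha=m/(l-1)$. Integrate over $u\in\mathcal C$ with $n^{-\kappa}\le|u|\le r_1$, where $\kappa>0$ is small and fixed. For large $n$ we obtain a choice of $(t_j)$ and a set $H$ of pairs $(u,h)$, with $u$ in this region, such that
$$\rho_{s(u)}(h)\gtrsim n|u|^m\ \text{ on }H,\qquad|H|\gtrsim\frac{\log n}n.$$

Let $0<\eta\le\delta^2$. In $\mathbb R\times\mathbb R^{m-1}\times\mathbb R\times\mathbb R^{d-m-1}$ define
$$E=\big\{(\eta v,z,y,y''):\ 0\le v<1,\ |z|\le\eta^2,\ |y-\eta\zeta(v)|\le2\eta\delta,\ |y''|\le2\big\},$$
and let
$$G=\big\{(u,\varphi(u)+\eta h,x''):\ (u,h)\in H,\ |x''|\le1\big\}.$$
Factors of dimension zero are omitted. Then $|E|\approx\eta^{2m}\delta$, $|G|\gtrsim\eta(\log n)/n$, and $G\subset[-2,2]^d$.

Fix $x=(u,\varphi(u)+\eta h,x'')\in G$. If $x-\gamma(t)\in E$, then $|t-u|\lesssim\eta\ll|u|$. In particular $|t|<2|u|$ and $k(t)\gtrsim|u|^{-m}$, so there is no cancellation in $T_\gamma1_E(x)$.

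For $t=u-(\eta v,z)$ with $0\le v<1$ and $|z|\le\eta^2$, coordinate $m+1$ of $x-\gamma(t)$ equals
$$\eta h+\varphi(u)-\varphi(t)=\eta\big(h+s(u)v\big)+O(\eta^2).$$
Hence $x-\gamma(t)\in E$ whenever $|h-X_{s(u)}(v)|\le\delta$. These $t$ have measure $\gtrsim\eta^{2m-1}\delta\rho_{s(u)}(h)$. Consequently
$$\min\big(\mathcal M_\gamma1_E,|T_\gamma1_E|\big)>c'n\delta\eta^{2m-1}\quad\text{on }G.$$

Given a small $\lambda$, let $n$ be the largest integer with $\delta^{4m}\ge\lambda$, and define $\eta$ by $c'n\delta\eta^{2m-1}=\lambda$. Then $\eta\le\delta^2$, $n\approx\log(1/\lambda)$, and $\lambda|G|\gtrsim|E|\log n$. Only parameters $t$ close to $u$ contribute, so the same estimate holds for the untruncated operators along the parabola. ∎

## 4. Proof of Theorem B

From now on $m=d-1$. For $0\le g\in L^1(\mathbb R^2)$ and an interval $\mathcal T\subset(0,\infty)$, put
$$Rg(t,x)=\int g(x-tv,v)\,dv,\qquad \mathcal N_{\mathcal T}(g)=\int_{\mathcal T}t^{m-1}\big|\{x:Rg(t,x)>t^m\}\big|\,dt.$$
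Write $\mathcal N=\mathcal N_{(0,\infty)}$. These functionals are monotone in $g$ and have two further properties.

*Semicontinuity.* If $Rg_n(t,\cdot)\to Rg(t,\cdot)$ in $L^1(\mathbb R)$ for every $t>0$, then $\liminf\mathcal N_{\mathcal T}(g_n)\ge\mathcal N_{\mathcal T}(g)$, by Fatou's lemma. This applies in particular if $g_n\to g$ in $L^1$.

*Scaling.* Let $p,T>0$ and $w=pT^{-m}$. Let $\tilde g$ be $p$ times the push-forward of $g$ under $(y,v)\mapsto(y_0+wy,\ v_0+wv/T)$. Then $R\tilde g(t,y_0+tv_0+wx)=T^mRg(t/T,x)$, and so
$$\mathcal N_{T\mathcal T}(\tilde g)=p\,\mathcal N_{\mathcal T}(g).\tag{4}$$

Proposition 2 will show that $\mathcal N(g)/\|g\|_1$ is unbounded. The main point is that this remains true for tensor products.

**Proposition 3.** *The supremum of $\mathcal N(\mu\otimes\nu)$, over compactly supported probability densities $\mu,\nu$ on $\mathbb R$, is infinite.*

*Proof.* Suppose that the supremum is $A<\infty$. By (4),
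$$\mathcal N(\mu\otimes\nu)\le A\|\mu\|_1\|\nu\|_1\tag{5}$$
for all nonnegative compactly supported $\mu,\nu\in L^1$.

Use Proposition 2 with $\alpha=m$, and let
$$G_0=\{(y,-v):0\le v<1,\ |y-\zeta(v)|\le\delta\}.$$
For $\kappa=1/(2\delta cn)$, the function $g=\kappa1_{G_0}$ satisfies $Rg(t,\cdot)=\rho_t/(cn)$. So $\|g\|_1=1/(cn)$ and $\mathbb E\mathcal N(g)\gtrsim(\log n)/n$. Take $n$ large, fix a suitable $(t_j)$, and use semicontinuity. We obtain a finite union $G_1$ of squares of one dyadic grid with
$$\mathcal N(\kappa1_{G_1})>A\kappa|G_1|.$$

Choose an interval $L$, made of grid intervals, with $G_1\subset L^2$. Call a triple $(\mu,\nu,G)$ *admissible* if:

- $\mu,\nu\ge0$ are integrable, supported in $L$, and have positive mass on each grid interval of $L$;
- $G\subset L^2$ is a union of grid squares;
- $\mathcal N\big((\mu\otimes\nu)1_G\big)>A\int_G\mu\otimes\nu$.

The triple $(\kappa1_L,1_L,G_1)$ is admissible. We show that any missing grid square can be added to $G$, after changing $\mu$ and $\nu$. After finitely many steps $G=L^2$, which contradicts (5).

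Let $(\mu,\nu,G)$ be admissible, let $I\times J$ be a missing square, and put $q=\mu(I)\nu(J)$. Choose $T_0<\infty$ and $\varepsilon>0$ such that
$$\mathcal N_{(0,T_0)}\big((\mu\otimes\nu)1_G\big)>A\int_G\mu\otimes\nu+\varepsilon q.\tag{6}$$
Choose compactly supported probability densities $\mu_0,\nu_0$ and a compact interval $\mathcal T\subset(0,\infty)$ with $\mathcal N_{\mathcal T}(\mu_0\otimes\nu_0)>A-\varepsilon$.

For an integer $N$, let $y_1<\dots<y_N$ be $(i-\frac12)/N$-quantiles of $\mu|_I/\mu(I)$. Let $v_1<\dots<v_N$ be the corresponding quantiles of $\nu|_J/\nu(J)$. These are interior points of $I$ and $J$. Put $p=q/N^2$ and $w=pT^{-m}$, with $T$ chosen below. Let $\mu'=\mu$ off $I$ and $\nu'=\nu$ off $J$, and set
$$\mu'|_I=\frac{\mu(I)}N\sum_i\frac1w\,\mu_0\Big(\frac{\cdot-y_i}w\Big),\qquad\nu'|_J=\frac{\nu(J)}N\sum_j\frac Tw\,\nu_0\Big(\frac{\cdot-v_j}{w/T}\Big).$$

The product $\mu'|_I\otimes\nu'|_J$ is a sum of $N^2$ rescaled copies $g_{ij}$ of $\mu_0\otimes\nu_0$, as in (4). For $t\in T\mathcal T$, the function $Rg_{ij}(t,\cdot)$ is supported within $O(w)$ of $y_i+tv_j$. As $T\to\infty$, these $N^2$ points stay uniformly separated while $w\to0$.

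We can therefore choose $T=T(N)\ge N$ so that these supports are disjoint, the new densities are supported in $I$ and $J$, and $T\mathcal T\subset(T_0,\infty)$. Then (4) gives
$$\mathcal N_{T\mathcal T}\big((\mu'\otimes\nu')1_{I\times J}\big)\ge(A-\varepsilon)q.\tag{7}$$

As $N\to\infty$, we have $\mu'|_I\to\mu|_I$ and $\nu'|_J\to\nu|_J$ weakly as measures. On each square $I'\times J'$ of $G$, **at most one of the two factors has changed**. So, for fixed $t>0$, the function $R(\mu'|_{I'}\otimes\nu'|_{J'})(t,\cdot)$ is the convolution of a fixed $L^1$ function with a weakly convergent sequence of positive measures supported in a fixed compact set. Such convolutions converge in $L^1$, as one sees by approximating the fixed function by a continuous one of compact support.

The masses of all grid intervals are unchanged. By semicontinuity, (6) therefore holds for $\mu',\nu'$ when $N$ is large. Adding (7), which concerns a disjoint range of $t$, shows that $(\mu',\nu',G\cup(I\times J))$ is admissible. ∎

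**Construction of $\Omega$.** If $d\ge3$, fix disjoint dyadic cubes $B_n\subset[0,1]^{d-2}$. If $d=2$, omit all factors involving $B_n$, $\chi_n$ or $x'$ below.

Choose compactly supported probability densities $\mu_n,\nu_n$ with
$$|B_n|\,\mathcal N(\mu_n\otimes\nu_n)>8^n.$$
By scaling and semicontinuity, we may assume that $\nu_n$ is a dyadic step function supported in $[0,1]$.

Let $\chi_n$ be $1_{B_n}$ times a Rademacher function of the first variable. If its frequency is high enough, $\nu_n\otimes\chi_n$ is a linear combination of $L^1$-normalized Haar functions on disjoint dyadic cubes, with coefficients of total modulus $|B_n|\le1$. Put
$$\omega=\sum_{n\ge1}2^{-n}\nu_n\otimes\chi_n\in L^1([0,1]^m),\qquad\mathcal K(t,x)=t^{-d}\omega(x/t)\quad(t>0,\ x\in\mathbb R^m).$$
Extend $\mathcal K$ to be odd, and let $\Omega=\mathcal K|_{S^{d-1}}$.

The map $(t,x)\mapsto x/t$ carries $\Omega\,d\sigma$ on the hemisphere $t>0$ to $\omega(v)\,dv$, and it is bi-Lipschitz over $[0,1]^m$. Hence $\Omega\in L^1$. If $d\ge3$, each Haar function corresponds to a bounded multiple of an atom on the sphere, so $\Omega\in H^1(S^{d-1})$.

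Let $P_n$ be the probability measure $\delta_0\otimes\mu_n\otimes\delta_0$ in the variables $(t,x_1,x')$. On $\{t>0\}$, the function $\mathcal K*P_n$ is locally integrable and
$$|\mathcal K*P_n(t,x_1,x')|\ge2^{-n}t^{-m}R(\mu_n\otimes\nu_n)(t,x_1)\,1_{B_n}(x'/t).$$
For $d=2$ this follows from positivity. For $d\ge3$ it follows from the disjointness of the $B_n$. So $|\mathcal K*P_n|>2^{-n}$ on a subset of $\{t>0\}$ of measure greater than $8^n$.

Mollify $P_n$ at a sufficiently small scale $\epsilon$. By convergence in $L^1_{\rm loc}(\{t>0\})$, we obtain a smooth compactly supported probability density $f_n$, supported in $\{|t|\le\epsilon\}$, and a compact set $G_n\subset\{t\ge2\epsilon\}$, such that
$$|T_\Omega f_n|>2^{-n}\ \text{ on }G_n,\qquad|G_n|>8^n.\tag{8}$$
At a point $(t,x)\in G_n$, only vectors $y$ with $|y|\approx t$ contribute to $T_\Omega f_n$. Hence $\mathcal M_\Omega f_n\gtrsim|T_\Omega f_n|$ on $G_n$. Both weak type inequalities fail. ∎

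## 5. Proof of Theorem C

In this section implicit constants depend only on $d$. Let $B=\{u\in\mathbb R^m:|u|\le\frac12\}$ and $\varphi(u)=\sqrt{1-|u|^2}$. The map $\nabla\varphi$ is a diffeomorphism from the open unit ball onto $\mathbb R^m$. For compact $S\subset B$, put
$$A_r^Sf(x)=\int_Sf\big(x-r(u,\varphi(u))\big)\,du,\qquad\Gamma(S)=\sup_f\Big|\Big\{\sup_{r\in2^{\mathbb Z}}A^S_rf>1\Big\}\Big|,$$
where $f$ ranges over bounded, compactly supported probability densities.

**Assume that $\mathcal M_{\rm lac}$ is of weak type (1,1).** Then $\Gamma(S)\le\Gamma(B)<\infty$. We record two simple facts.

**(F1)** Given $S$ and $\varepsilon>0$, every compact $S_0\subset S$ with $|S\setminus S_0|$ small enough satisfies $\Gamma(S_0)\ge\Gamma(S)-\varepsilon$. Indeed, $A_r^{S_0}f\ge A_r^Sf-|S\setminus S_0|\,\|f\|_\infty$.

**(F2)** Let $f$ be a compactly supported probability measure, and let $\mathcal R\subset2^{\mathbb Z}$ be finite. If $A_r^Sf\in L^1$ for $r\in\mathcal R$, then $|\{\max_{r\in\mathcal R}A_r^Sf>1\}|\le\Gamma(S)$. This follows by mollification.

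**Proposition 4.** *There is $c_0=c_0(d)>0$ with the following property. Let $K\ge2$ be an integer, $M=2^K$ and $b=M^m$. Let $e\in\mathbb R^m$ be a unit vector, $s(u)=e\cdot\nabla\varphi(u)$, and $p<q$. Let $S,U\subset B$ be compact, with*
$$s(U)\subset[p,q],\qquad s(S)\cap[p,q]=\emptyset.$$
*Then there is a compact $S'\subset U$ such that*
$$|S'|\ge\frac{|U|}{16b^2},\qquad\Gamma(S\cup S')\ge\Gamma(S)+c_0K|S'|.$$

### 5.1. Proposition 4 implies Theorem C

Fix $K$ and start with $S=\emptyset$. As long as $|S|<|B|/2$, perform the following round.

Choose a compact $U\subset B\setminus S$ with $|U|\ge|B|/2$. Let $Z$ be Falconer's null set. Replace $S$ by a compact subset whose image under $\nabla\varphi$ misses $Z$. By (F1), in round $j$ we can do this while decreasing $|S|$ by at most $|B|/(128b^2)$ and $\Gamma(S)$ by at most $2^{-j}$.

Every point of $\nabla\varphi(U)$ now lies on a hyperplane that misses the compact set $\nabla\varphi(S)$. By compactness, $U$ is covered by finitely many sets
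$$V_i=\{u\in B:e_i\cdot\nabla\varphi(u)\in[p_i,q_i]\},\qquad p_i<q_i,$$
all disjoint from $S$. Choose compact sets
$$U_i\subset(U\cap V_i)\setminus\bigcup_{l>i}V_l,\qquad \sum_i|U_i|\ge|B|/4.$$

Apply Proposition 4 successively to $U_1,U_2,\dots$, each time adjoining the new set $S_i'\subset U_i$ to $S$. This is legitimate because $V_i$ misses $U_1,\dots,U_{i-1}$. In total we add a set of measure $\mu\ge|B|/(64b^2)$, and $\Gamma$ increases by at least $c_0K\mu$.

Each round increases $|S|$ by at least $|B|/(128b^2)$, so the process stops. By then the total measure added is at least $|B|/2$. Hence
$$\Gamma(B)\ge c_0K|B|/2-1.$$
Since $K$ is arbitrary, this contradicts $\Gamma(B)<\infty$. ∎

### 5.2. Proof of Proposition 4

We may assume that $|U|>0$ and, by rotation, that $e$ is the first coordinate vector. Put $\varepsilon=c_0K|U|/(16b^2)$. The dimensional constant $c_0$ is specified in Step 3.

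Choose a bounded, compactly supported probability density $f$, a finite set $\mathcal R\subset2^{\mathbb Z}$, and $\theta>0$, such that the bounded set
$$O=\Big\{\max_{r\in\mathcal R}A^S_rf>1+\theta\Big\}$$
has measure greater than $\Gamma(S)-\varepsilon$.

The remaining parameters are chosen in this order:

1. a large radius $r_0\in2^{\mathbb Z}$;
2. a large integer $n$;
3. the points $t_j$;
4. a small $\eta>0$;
5. a small $\ell>0$.

**Step 1: the tree.** Use the construction of Section 2 in base $b$, with
$$\Delta=(q-p)/n,\qquad I_j=[p+(j-1)\Delta,\ p+j\Delta]\quad(j\ge1),\qquad\delta=b^{-n}\Delta.$$

Fix a compact neighbourhood $S^+$ of $S$ and $a>0$ such that ${\rm dist}(s(u),[p,q])\ge a$ on $S^+$. Apply Lemma 1 with $s=s(u)$, $u\in S^+$. For large $n$, the indices with $a_i\ge a/2$ contribute $O(1/a)$. The other indices satisfy $i>n+a/(2\Delta)$ and contribute $O(b^{1-a/(2\Delta)}/\Delta)$. Thus
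$$\mathbb E\int_{S^+}\|\rho_{s(u)}\|_2^2\,du\quad\text{is bounded as }n\to\infty.\tag{9}$$

For $1\le J\le n$ define the tail density
$$\tau_{J,s}(h)=\frac1{2\delta}\Big|\Big\{v:\Big|\sum_{l>J}d_lb^{-l}(t_l-s)-h\Big|\le\delta\Big\}\Big|.$$
It equals $b^J\rho'_s(b^Jh)$, where $\rho'$ is built from the intervals $(I_l)_{l>J}$ and the width $b^J\delta$. If $s$ lies in the closed middle third of $I_J$, Lemma 1 gives $\mathbb E\|\tau_{J,s}\|_2^2\le C_1b^J/\Delta$, with $C_1$ absolute.

Let $Q_J$ be the set of $u\in U$ such that $s(u)$ lies in that middle third and
$$|s(u)-t_J|\le\Delta/b,\qquad\|\tau_{J,s(u)}\|_2^2\le2C_1b^J/\Delta.\tag{10}$$
The sets $Q_J$ are compact and disjoint. Put $Q=\bigcup_{J\le n}Q_J$.

When $s(u)$ lies in the middle third of $I_J$, the two events in (10) are independent. Their probabilities are $2/b$ and at least $1/2$. The measure of the set of $u\in U$ with $s(u)$ in some middle third tends to $|U|/3$ as $n\to\infty$, because $s$ pushes Lebesgue measure forward to an absolutely continuous measure.

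So $\mathbb E|Q|\ge|U|/(4b)$ for large $n$. Since $|Q|\le|U|$, the event $|Q|\ge|U|/(8b)$ has probability at least $1/(8b)$. By (9) and Markov's inequality, we can fix $(t_j)$ such that
$$|Q|\ge\frac{|U|}{8b},\qquad\int_{S^+}\|\rho_{s(u)}\|_2^2\,du\le C_*,\tag{11}$$
where $C_*$ **does not depend on $n$**.

**Step 2: a measure in $\mathbb R^d$.** Write each digit in base $M$:
$$d_j=\sum_{i=1}^m\epsilon_{j,i}M^{m-i},\qquad\epsilon_j=(\epsilon_{j,1},\dots,\epsilon_{j,m})\in\{0,\dots,M-1\}^m.$$
For small $\eta\le1/M$, put
$$W(v)=\Big(v,\ \sum_j\eta^j\epsilon_{j,2},\ \dots,\ \sum_j\eta^j\epsilon_{j,m}\Big),\qquad\Lambda_J={\rm diag}\big(b^{-J}M^{m-1},\eta^J,\dots,\eta^J\big).$$
For $d=2$ this means $W(v)=v$ and $\Lambda_J=b^{-J}$. We may assume $|W|\le2$. If $v$ has *prefix* $\pi=(d_1,\dots,d_{J-1})$, then
$$W(v)\in W_\pi+\Lambda_J\big(\epsilon_J+[0,1]^m\big),\tag{12}$$
where $W_\pi$ depends only on $\pi$.

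Let $P_\ell$ be the law of $\ell\,(W(v),\zeta(v)+\xi)$, where $v\in[0,1)$ and $\xi\in[-\delta,\delta]$ are independent and uniform. Let $\Sigma\subset B$ be compact, and let $r$ belong to the finite set $\mathcal R\cup\{2r_0,\dots,2^Kr_0\}$.

For small $\ell$, use the coordinates $x=(ru,\ r\varphi(u)+\ell h)$, in which $dx=r^m\ell\,du\,dh$. A change of variables gives
$$A^\Sigma_rP_\ell(x)=r^{-m}\ell^{-1}F(u,h),$$
where
$$F(u,h)=\frac1{2\delta}\Big|\Big\{v:\ u-\tfrac\ell rW(v)\in\Sigma,\ \ |h-Y_u(v)|\le\delta\Big\}\Big|,\tag{13}$$
$$Y_u(v)=\zeta(v)-\frac r\ell\Big[\varphi(u)-\varphi\big(u-\tfrac\ell rW(v)\big)\Big].$$
In particular $\iint F=|\Sigma|$.

If $|u^*-u|\le2\ell/r$, Taylor's formula gives $Y_u(v)=X_{s(u^*)}(v)+O(M\eta+\ell/r)$. Take $\eta$ and $\ell$ so small that this error is at most $\delta$. Then
$$1_{\{|h-Y_u(v)|\le\delta\}}\le\sum_\pm1_{\{|h\pm\delta-X_{s(u^*)}(v)|\le\delta\}}.\tag{14}$$
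Taking $\Sigma=S$ and $u^*=u$, and using (11), we get for small $\ell$
$$\|A_r^SP_\ell\|_2^2\le4C_*r^{-m}\ell^{-1}\qquad(r\in\mathcal R).\tag{15}$$

**Step 3: one set of directions works at $K$ radii.** Define
$$S'=\bigcup_{J\le n}\Big(Q_J\cap\frac\ell{r_0}\Lambda_J\big([0,1]^m+M\mathbb Z^m\big)\Big).$$
The periodic sets here have density $1/b$, so $|S'|\to|Q|/b$ as $\ell\to0$. For small $\ell$ we therefore have $|S'|\approx|Q|/b$ and $|S'|\ge|U|/(16b^2)$.

Fix $1\le k\le K$. Let $F$ be given by (13) with $\Sigma=S'$ and $r=2^kr_0$. We claim that, for small $\ell$,
$$|\{F>0\}|\lesssim2^{-km}\Delta|S'|,\qquad\|F\|_2^2\lesssim2^{km}\Delta^{-1}|S'|.\tag{16}$$

The function $F(u,\cdot)$ vanishes unless $u$ lies in the closed $2\ell/r$-neighbourhood $Q_J^+$ of some $Q_J$. These neighbourhoods are disjoint for small $\ell$. Fix $u\in Q_J^+$ and a nearest point $u^*\in Q_J$. Write $s=s(u^*)$ and $w=b^{-J}\Delta\ge\delta$. Split $F=\sum_\pi F_\pi$ according to the $b^{J-1}$ possible prefixes of $v$.

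*Different prefixes hardly overlap.* By (3), (10) and (14), $F_\pi(u,\cdot)$ is supported within $6w$ of
$$h_\pi=\sum_{j<J}d_jb^{-j}(t_j-s).$$
The numbers $s-t_j$, for $j<J$, decrease in $j$ and are at least $\Delta/3$. So if two prefixes first differ in place $i$, then
$$|h_\pi-h_{\pi'}|\ge(s-t_i)\Big(b^{-i}-\sum_{i<j<J}(b-1)b^{-j}\Big)\ge\frac\Delta3\,b^{1-J}\ge w.$$
The supports of the $F_\pi(u,\cdot)$ thus have overlap at most $13$. Their total length is $O(\Delta)$.

*Few digits contribute.* Put $z=\Lambda_J^{-1}(ru/\ell-W_\pi)$. By (12), the condition $u-\frac\ell rW(v)\in S'$ forces
$$z\in\epsilon_J+[0,2^k+1]^m+2^kM\mathbb Z^m.\tag{17}$$
For given $u$ and $\pi$, at most $(2^k+2)^m$ values of $d_J$ satisfy (17). By (14), each of them contributes to $F_\pi(u,\cdot)$ at most the sum of two translates of $b^{-J}\tau_{J,s}$. Hence (10) gives
$$\|F_\pi(u,\cdot)\|_2^2\lesssim2^{2km}b^{-J}/\Delta.\tag{18}$$

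*Few $u$ contribute.* Since $2^k\le M$, condition (17) forces $z\in[0,2M]^m+2^kM\mathbb Z^m$. For fixed $\pi$, this confines $u$ to a periodic set of density $2^m2^{-km}$ whose periods tend to zero with $\ell$. Let $Q_{J,\pi}$ be the part of $Q_J^+$ in that set. Since $|Q_J^+\setminus Q_J|\to0$, we have for small $\ell$
$$\sum_{J\le n}\sum_\pi b^{-J}|Q_{J,\pi}|\lesssim2^{-km}|Q|/b\approx2^{-km}|S'|.\tag{19}$$

The bound $12b^{-J}\Delta$ on the length of each support, together with (19), gives the first inequality in (16). Bounded overlap, (18) and (19) give the second.

Now apply (2) to $F$ and return to the variable $x$. The powers of $2^k$ cancel. We obtain a dimensional constant $c_1>0$ and sets $G_k$ such that
$$A^{S'}_{2^kr_0}P_\ell>\frac{c_1}{r_0^m\ell\Delta}\ \text{ on }G_k,\qquad|G_k|\gtrsim r_0^m\ell\Delta\,|S'|.$$
Each $G_k$ meets every line parallel to the $x_d$-axis in length $O(\ell\Delta)$. For small $\ell$ the $G_k$ are disjoint, since $G_k$ lies close to the sphere of radius $2^kr_0$.

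Take
$$\ell=\frac{c_1}{Nr_0^m\Delta},$$
where $N$ is a large integer, and put $G=\bigcup_{k=1}^KG_k$. For a dimensional constant $c_0>0$, which we now fix,
$$\max_{1\le k\le K}A^{S'}_{2^kr_0}P_\ell>N\ \text{ on }G,\qquad|G|\ge4c_0K|S'|/N.\tag{20}$$
The vertical sections of $G$ have length $O(K/(Nr_0^m))$.

**Step 4: random copies.** Let $y_1,\dots,y_N$ be independent points with density $f$, and put
$$f_N=\frac1N\sum_{i=1}^NP_\ell(\cdot-y_i).$$

*The new level set.* By (20), $\max_kA^{S'}_{2^kr_0}f_N>1$ on $G^*=\bigcup_i(G+y_i)$. For $r_0$ large, $G^*$ is disjoint from $O$. By the bound on vertical sections,
$$g(x):=\mathbb P(x\in G+y_1)\lesssim\|f\|_\infty({\rm diam}\,{\rm supp}f)^m\frac K{Nr_0^m}.$$
So $g\le1/N$ if $r_0$ is large in terms of $f$ and $K$. These are the only two requirements on $r_0$. It follows that
$$\mathbb E|G^*|=\int\big(1-(1-g)^N\big)\ge\frac N2\int g=\frac N2|G|\ge2c_0K|S'|.$$

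*The old level set.* For $r\in\mathcal R$ we have $\mathbb EA^S_rf_N=(A_r^Sf)*P_\ell$. By independence and (15),
$$\mathbb E\big\|A^S_rf_N-(A^S_rf)*P_\ell\big\|_2^2\le\frac{4C_*}{N\ell r^m}=\frac{4C_*r_0^m}{c_1r^m}\,\Delta.$$
Since $C_*$ does not depend on $n$, the right side is as small as we wish when $n$ is large, uniformly in $N$. With $n$ fixed, $(A_r^Sf)*P_\ell\to A_r^Sf$ in $L^2$ as $N\to\infty$. By Chebyshev's inequality, we may therefore assume that
$$O^*=O\cap\Big\{\max_{r\in\mathcal R}A_r^Sf_N>1\Big\}$$
satisfies $\mathbb E|O^*|\ge|O|-\varepsilon$.

Some choice of the $y_i$ thus gives
$$|O^*|+|G^*|\ge\Gamma(S)-2\varepsilon+2c_0K|S'|.$$
The same argument applies with any smaller value of $\varepsilon$, since neither $c_0$ nor the bound $|S'|\ge|U|/(16b^2)$ depends on it. Running it with $\varepsilon/2$ in place of $\varepsilon$, and using (F2), we obtain
$$\Gamma(S\cup S')\ge\Gamma(S)-\varepsilon+2c_0K|S'|\ge\Gamma(S)+c_0K|S'|.\qquad∎$$

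## 6. Proofs of the corollaries

**Proof of Corollary D.** We use Stein's random translation argument [St1]. In the cases of Theorems B and C, put $\Phi(t)=t$. In the case of Theorem A, replace $\Phi(t)$ by $\Phi(t)+t$.

For each $n$ there are $f_n\ge0$ and a set $G_n\subset[-2,2]^d$ of positive measure such that
$$\sup_{r<1/n}A_rf_n>n\ \text{ on }G_n,\qquad\int\Phi(f_n)\le2^{-n}|G_n|.$$
For Theorems B and C, take an example violating the weak type inequality by a large factor. Restrict to bounded radii and a bounded part of the level set, and dilate by a power of $2$. For Theorem A, take $r_0=1/n$, $\lambda=n/a$ and $f_n=a1_E$, where $a$ is large and $\Phi(a)/(a\log\log a)$ is sufficiently small.

Choose $N_n=\lceil n(2n)^d/|G_n|\rceil$ independent uniform points $y_{n,i}\in[-n,n]^d$. A point of $[-n+2,n-2]^d$ is missed by all the sets $G_n+y_{n,i}$ with probability at most $e^{-n}$. By Borel–Cantelli and Fubini, there is a choice of points for which almost every $x$ is covered for all large $n$.

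Put $f=\sup_{n,i}f_n(\cdot-y_{n,i})$. Then $\limsup_{r\to0}A_rf=\infty$ almost everywhere, and
$$\int\Phi(f)\le\sum_nN_n2^{-n}|G_n|<\infty.\qquad∎$$

**Proof of Corollary E.** Put $\epsilon_1=1$. Given $\epsilon_n$, dilate the example (8) so that ${\rm supp}f_n$ and $G_n$ lie in the ball of radius $\epsilon_n/2$ about the origin. Choose $0<\epsilon_{n+1}<\frac12{\rm dist}(G_n,{\rm supp}f_n)$. Let $a=\sum_n2^{-n}1_{(\epsilon_{n+1},\epsilon_n]}$.

The resulting operator is $T=\sum_n2^{-n}\chi T_n\chi$, where $T_n$ is the truncation of $T_\Omega$ to $\epsilon_{n+1}<|y|\le\epsilon_n$. By the method of rotations, the $T_n$ are uniformly bounded on $L^p$. Each has an integrable convolution kernel, so $\chi T_n\chi$ is compact. Hence $T$ is compact on $L^p$.

On $G_n$ we have $Tf_n=2^{-n}T_\Omega f_n$. By (8) and dilation invariance, $\|Tf_n\|_{L^{1,\infty}}\ge2^n\|f_n\|_1$. ∎
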